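# Kolmogorov's limit theorem and the Fyodorov–Hiary–Keating law for Wigner matrices and β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the Kolmogorov distance between the empirical spectral distribution of a Wigner matrix and the semicircle law. We also prove that the centred maximum of the log-characteristic polynomial over a bulk interval converges in law. Both limits are Gumbel laws shifted by the logarithm of a critical Gaussian multiplicative chaos. Both results also hold for one-cut β-ensembles, for every β > 0. The main tool is a coupling with the circular β-ensemble that is accurate to less than one eigenvalue spacing across the whole bulk.

## 1. Results

### Previous work

Let $F_N$ be the empirical spectral distribution function of a Wigner matrix, $G$ the semicircle distribution function, and $\|\cdot\|$ the supremum norm. Bobkov and Götze [BG] proved $\mathbb E\|F_N-G\|\le CN^{-2/3}\log^{1/3}N$ under a log-Sobolev hypothesis. Their point of comparison was the i.i.d. case, where Kolmogorov's theorem gives the exact limit law.

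The spectral analogue of Kolmogorov's theorem belongs to the Fyodorov–Hiary–Keating programme [FHK, FS, FL], because $N(F_N-G)$ is a multiple of the imaginary part of the centred log-characteristic polynomial. The maxima of both the real and the imaginary part are predicted to be centred at a multiple of
$$m_N=\log N-\tfrac34\log\log N .$$
The best previous results are as follows.

- The rate $N^{-1}$ is known up to subpolynomial factors [EYY1], later logarithmic ones [GNTT].
- The leading term $\log N$ is known for the counting function of unitary-invariant ensembles [CFLW]. Bourgade, Lopatto and Zeitouni [BLZ] obtained it in the bulk for both parts, for Wigner matrices and β-ensembles.
- Augeri and Zeitouni [AZ] obtained the second-order term of the real part for Gaussian β-ensembles.
- For the circular ensemble CβE, tightness is due to [CMN], convergence to Paquette and Zeitouni [PZ], and the identification of the limit to [LNPZ].

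To my knowledge, even tightness was open for every ensemble considered below, including the GUE. Convergence of the maximum of the real part is Problem 1 of [BLZ].

### Models

**(B)** The points $\lambda_1<\dots<\lambda_N$ have density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\frac{\beta N}2\sum V(\lambda_i)}$, with $\beta>0$. The potential satisfies (A1)–(A4) of [BMP]. That is, $V$ is real analytic and obeys their growth condition; the equilibrium density $\rho$ is $\sqrt{(x-E_-)(E_+-x)}$ times a positive analytic function on $[E_-,E_+]$; and the effective potential is minimal only on that interval.

**(W)** The $\lambda_i$ are the eigenvalues of a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H=(\xi_{jk}/\sqrt N)$. The entries with $j\le k$ are independent and centred, with stretched-exponential tails. Off-diagonal entries have a fixed common law with $\mathbb E|\xi_{12}|^2=1$. If they are complex, their real and imaginary parts are independent with variance $1/2$. Diagonal entries have a fixed common law with variance $1$ or $2/\beta$. Here $\rho$ is the semicircle density and $E_\pm=\pm2$.

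In both cases let $F_N$ be the empirical distribution function and $G$ the distribution function of $\rho$. Put
$$L_N(z)=\sum_j\log(z-\lambda_j)-N\int\log(z-x)\rho(x)\,dx,\qquad \mathcal L_N(s)=L_N(G^{-1}(s)+i0).$$
On the real line, $\operatorname{Im}L_N=\pi N(G-F_N)$. For any complex function or distribution $\mathcal L$, write
$$\mathcal L^0=\sqrt{\beta/2}\,\operatorname{Re}\mathcal L,\qquad \mathcal L^\pm=\pm\sqrt{\beta/2}\,\operatorname{Im}\mathcal L .$$

Define $\omega(z)$ by $z=\frac{E_++E_-}2+\frac{E_+-E_-}4(\omega+\omega^{-1})$ and $|\omega|<1$. In model (B), the central limit theorem for smooth linear statistics [Jo, BLS] says that $\mathcal L_N$ converges in law, as a distribution on $(0,1)$, to the boundary value $\mathcal L$ of
$$\sqrt{2/\beta}\sum_{k\ge1}k^{-1/2}\mathcal N_k\,\omega^k+\mathfrak m(z).$$
The $\mathcal N_k$ are independent standard normals. The function $\mathfrak m$ is deterministic, with smooth boundary values in the bulk. For $V=x^2/2$ it is $(\frac1\beta-\frac12)\log(1-\omega^2)$.

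In model (W), put $\kappa_2=\mathbb E\xi_{11}^2-2/\beta$ and $\kappa_4=\mathbb E|\xi_{12}|^4-1-2/\beta$. Define $\mathcal L$ by modifying the field for $V=x^2/2$: add $\kappa_2$ and $\kappa_4/2$ to the variances of the coefficients of $\omega$ and $\omega^2$, and add $-\frac12\kappa_2\omega^2-\frac14\kappa_4\omega^4$ to the mean.

Each $Y=\mathcal L^\#$, for $\#\in\{+,-,0\}$, has covariance $-\frac12\log|s-s'|$ plus a smooth kernel. Its critical chaos is
$$Z[Y](ds)=\lim_{r\to0}r\sqrt{\log(1/r)}\;e^{2(Y*\vartheta_r)(s)}\,ds,$$
where $\vartheta_r$ is a fixed smooth mollifier at scale $r$.

### New results

**Theorem 1.** There are constants $c_\beta,c'_\beta\in(0,\infty)$, depending only on $\beta$, such that the following holds in models (B) and (W).

(a) The masses $Z^\pm=Z[\mathcal L^\pm]((0,1))$ lie in $(0,\infty)$ almost surely, and for every real $y$,
$$\mathbb P\Big(\pi\sqrt{\beta/2}\;N\|F_N-G\|\le m_N+y\Big)\to\mathbb E\exp\big(-c_\beta e^{-2y}(Z^++Z^-)\big).$$
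More precisely, $\mathbb P(\sup\mathcal L_N^\pm\le m_N+y_\pm\text{ for both signs})\to\mathbb E\exp(-c_\beta\sum_\pm e^{-2y_\pm}Z^\pm)$.

(b) For every nondegenerate compact interval $I\subset(E_-,E_+)$,
$$\mathbb P\Big(\sqrt{\beta/2}\,\max_I\operatorname{Re}L_N\le m_N+y\Big)\to\mathbb E\exp\big(-c'_\beta e^{-2y}Z[\mathcal L^0](G(I))\big).$$

Part (a) includes the spectral edges. It covers the matrices of [BG] with i.i.d. entries, since a Poincaré inequality implies exponential tails. Part (b) gives the convergence asked for in Problem 1 of [BLZ], with the centring $N\int\log|E-x|\rho(x)dx$ used in their theorems. As in [PZ], the constants are not explicit.

**Theorem 2.** In model (B), let $I\subset(0,1)$ be compact. One can couple $(\lambda_i)$ with the angles $(\theta_i)$ of a CβE rotated by a random angle of order $1/N$, and with a smooth random function $\psi$ not depending on $N$, so that
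$$\max_{i/N\in I}\Big|NG(\lambda_i)-\frac{N\theta_i}{2\pi}-\psi(i/N)\Big|\to0\quad\text{in probability.}$$

Sections 3–5 construct the coupling and show that the law of the extremes, conditional on the Gaussian field, is local and universal. Section 6 identifies this law on the circle, using [PZ] and [LNPZ]. Section 7 treats the edges and Section 8 treats Wigner matrices.

Coupling particle systems through shared Brownian motions comes from [BEYY, Bo]. Feeding local averages into a maximum principle is an idea of [BY].

## 2. Preliminaries

We use the following facts about critical chaos [DRSV, JSW, Po].

- The limit defining $Z[Y]$ exists in probability. It is locally finite and non-atomic, and it charges every interval.
- By its definition, $Z[Y+\psi]=e^{2\psi}Z[Y]$ for continuous, possibly random, $\psi$.
- $Z[Y]$ and $Z[-Y]$ are mutually singular, since they are carried by thick points of opposite signs.

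The next lemma is a version of the decomposition in [JSW].

**Lemma 3.** Suppose the means of two Gaussian fields on an open subset of $\mathbb R$ differ by a smooth function, and their covariances differ by a smooth kernel. Then, on any relatively compact open subset, they can be coupled to have a smooth difference.

*Proof.* Cut off the difference of the covariances to a smooth symmetric kernel on a torus. Its eigenvalues $\sigma_n$ decay faster than any power. Its eigenfunctions satisfy $\|e_n\|_{H^{4k}}\le C_k/|\sigma_n|$, so $\|e_n\|_{H^k}\le C_k|\sigma_n|^{-1/4}$ by interpolation. Hence its positive and negative parts are covariances of smooth Gaussian processes. Adding these independently to the two fields equalizes their covariances. Couple the two centred sums to be equal. ∎

We regard $\Xi_N^\#=\mathcal L_N^\#-m_N$ as an upper semicontinuous function with values in $[-\infty,\infty]$, and write $\Xi_N$ for the triple. With the Fell topology on hypographs, such functions form a compact metrizable space, on which adding a continuous function is a continuous operation. Laws are determined by the suprema over compact intervals. These suprema converge when the limit is almost surely $-\infty$ at the endpoints.

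Let $\mathrm{Poi}(Z)$ be the law of the function whose finite values are the points $(s,y)$ of a Poisson process of intensity $Z(ds)\,2e^{-2y}dy$. Adding $\psi$ turns $\mathrm{Poi}(Z)$ into $\mathrm{Poi}(e^{2\psi}Z)$. For complex $\psi$, the notation $\Xi+\psi$ means $(\Xi^\#+\psi^\#)_\#$.

Write $f_N\simeq f_N'$ on a set $S$ if, with probability tending to one, each $s\in S$ has an $s'$ with $|s-s'|\le N^{-1/2}$ and $f_N(s)\le f_N'(s')+o(1)$ uniformly, and the same holds with the roles exchanged. In that case $f_N-m_N$ and $f'_N-m_N$ have the same limits in the interior of $S$.

## 3. A common local form

Fix open intervals $J\Subset J^*\Subset(0,1)$ and a cutoff $\chi\in C_c^\infty(J^*)$ equal to $1$ near $\bar J$. All cutoffs take values in $[0,1]$. Let $K$ be a large integer, and put
$$A=K^{1/1000},\qquad W=\mathbb Z\cap KJ .$$
We write $X\prec Y$, or $X=O_\prec(Y)$, if $\|X\|_{L^q}\le C_{q,\varepsilon}K^\varepsilon Y$ for all $q$ and $\varepsilon>0$. Let $\mathcal Cg(s)=\mathrm{p.v.}\int g(s')(s-s')^{-1}ds'$.

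For an increasing configuration $(x_i)$, set
$$s_i=x_i/K,\qquad u_i=x_i-i+\tfrac12,\qquad h(s)=Ks-\max\{i:s_i\le s\},\qquad \mu=\sum_i\delta_{s_i}-K\,ds=-h'.$$

A random configuration is a **gas with bound $\Lambda$**, where $1\le\Lambda\le\log K$, if the following hold.

**(G1)** $\sup_{J^*}|h|\prec1$ and $u_i\prec1$ for $i\in KJ^*$. Moreover, $|x_i-i|\le A$ surely for $i\in KJ^*\setminus W$.

**(G2)** Given the other particles, $(x_i)_{i\in W}$ has density proportional to $e^{-\beta\mathcal H}$ on ordered configurations, where
$$b_i:=-K\,\partial_{x_i}\mathcal H=\sum_{j\ne i}\frac{\chi(s_j)}{s_i-s_j}-K\,\mathcal C\chi(s_i)+r(s_i).$$
Here $r$ is a smooth function on a fixed neighbourhood of $\bar J$, depending smoothly on $(x_i)_{i\in W}$.

**(G3)** The variable $R=\|r\|_{C^3}+\sup\{|\langle g,h\rangle|:g\in C_c^\infty(J^*),\ \|g\|_{C^3}\le1\}$ satisfies $\|R\|_{L^q}\le C_q\Lambda$ for all $q$.

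The **circular model** of size $n$ is the configuration with $x_{i+n}=x_i+n$ and density proportional to
$$e^{-\bar u^2/2}\prod_{1\le i<j\le n}\sin^\beta\frac{\pi(x_j-x_i)}n,\qquad \bar u=\frac1n\sum_{i=1}^nu_i,$$
on $x_1<\dots<x_n<x_1+n$. Making $\bar u$ uniform on $[0,1]$ instead would give exactly the CβE. So this model is a CβE rotated by an angle of order $1/n$, and $\bar u$ is a standard normal independent of that CβE.

For $n=K=N$, put
$$\mathcal L_N(s)=\sum_{j=1}^N\log\big(1-e^{2\pi i(s-s_j)}\big)+i\pi\bar u .$$
Then $\operatorname{Im}\mathcal L_N=\pi h$, as in model (B) with $x_i=NG(\lambda_i)$. By [JM], $\mathcal L_N$ converges as a distribution on the circle to a Gaussian field. Its components again have covariance $-\frac12\log|s-s'|$ plus a smooth kernel on $(0,1)$.

**Lemma 4.** After conditioning on the last requirement of (G1), which fails with probability $O(K^{-D})$ for every $D$, the following are gases, with uniform constants:

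1. $x_i=NG(\lambda_i)$ in model (B), for any $K\le N$, with $\Lambda=1$;
2. the circular model of size $MK$, for integers $M\le\log^2K$, with $\Lambda=\sqrt M$.

*Proof.* (1) Let $\nu_N=\sum\delta_{\lambda_i}-N\rho$. By [BMP, Theorem 1.1, Remark 1.2, Corollary 1.6], the Stieltjes transform of $\nu_N$ has $L^q$ norm at most $C_q/|\operatorname{Im}z|$ near $[E_-,E_+]$. Also, for $x\le N^{2/3}$, the probability of a particle at distance more than $xN^{-2/3}$ from the support is at most $Ce^{-cx^{3/4}}$.

Call $f$ a bump if it is supported in an interval of length $l$ near the support and $|f^{(k)}|\le Cl^{-k}$ for $k\le2$. The Helffer–Sjöstrand formula gives $\|\nu_N(f)\|_{L^q}\le C_q$ for every bump.

Put $\ell=(K/N)^{2/3}$. By dyadic decomposition and the tail bound, the same estimate holds in two further cases. One is when
$$|f^{(k)}(\lambda)|\le C\ell\,(\ell+|\lambda-E_-|)^{-1-k},\qquad k\le2. \tag{1}$$
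The other is when $f$ is a smooth step at scale $\ell$, located within $C\ell$ of $E_-$.

Let $\Gamma(s)=G^{-1}(Ks/N)$. By the square-root behaviour of $\rho$, the map $(\Gamma-E_-)/\ell$ is a diffeomorphism with uniform bounds on compact subsets of $(0,1)$. The step estimate therefore gives $\|\langle g,h\rangle\|_{L^q}\le C_q\|g\|_{C^1}$. Expanding $g$ in a Fourier series bounds the supremum in (G3).

An indicator lies between two steps of width $1/K$ in the variable $s$. Each of these is a step at scale $\ell$ plus $O(\log K)$ bumps. Hence $\|h(s)\|_{L^q}\le C_q\log K$, and (G1) follows from the monotonicity of the counting function.

Since $V'/2=\mathcal C\rho$ on the support, (G2) holds with
$$r(s)=\nu_N(S_s)-S_s(\Gamma(s))+\frac{\Gamma''(s)}{\beta\Gamma'(s)},\qquad S_s(\lambda)=\frac{\Gamma'(s)}{\Gamma(s)-\lambda}-\frac{\chi(\Gamma^{-1}\lambda)}{s-\Gamma^{-1}\lambda}.$$
The two poles cancel, and every $\partial_s^kS_s$ satisfies (1). Sobolev embedding in $s$ then bounds $\|r\|_{C^3}$.

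(2) At a fixed point, the imaginary part of the CβE log-characteristic polynomial is within $O(1)$ of a sum of independent symmetric variables with $L^q$ norms $O(k^{-1/2})$, $k\le n$. This is the Prüfer recursion of [CMN], and it gives (G1).

The Hessian of the negative log-density is at least $c/n$, and $\mathbb Eu_i=0$ by symmetry. For $M$-periodic $g$, integration over a period gives
$$\langle g,h\rangle=K^{-1}\sum_{i=1}^ng(i/K)u_i+O_\prec(\|g\|_{C^1}/K).$$
By Bakry–Émery concentration, $\|\langle g,h\rangle\|_{L^q}\le C_q\sqrt M(\|g\|_{L^2}+\|g\|_{C^1})$.

Now (G2) holds with $r(s)=\int S_s\,d\mu-S_s(s)-\bar u/(\beta M)$, where
$$S_s(s')=\frac\pi M\cot\frac{\pi(s-s')}M-\frac{\chi(s')}{s-s'}$$
on a period. All the functions $\partial_s^k\partial_{s'}S_s$ are bounded in $L^2$ and $C^1$, uniformly in $M$. This gives (G3). ∎

These moment bounds also make $\mathcal L_N$ tight in a local Sobolev space of large negative order. We use that topology for the fields.

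## 4. The coupling estimate

Freeze the particles outside $W$ and let the others evolve by
$$dx_i=\sqrt{2K/\beta}\,dB_i+b_i\,dt,\qquad i\in W. \tag{2}$$
The drift is a logarithmic repulsion plus a Lipschitz function. For every $\beta>0$, such an equation has a unique strong solution with no boundary term [CL, Le]. It is reversible for the Gibbs law, and we always start it from that law.

We also allow several windows with disjoint intervals $J^*$ to evolve at once. This changes nothing below.

Fix open intervals $I\Subset I_1\Subset J$ and a cutoff $\zeta\in C_c^\infty(J)$ equal to $1$ near $\bar I_1$. Let $P_a(s)=a/(\pi(s^2+a^2))$.

**Proposition 5.** Let two gases $x,y$ with bound $\Lambda$ evolve with the same Brownian motions, from arbitrarily coupled initial data. Put $D_t=h^x_t-h^y_t$. For each $T\in(0,1]$ there is a random function $\phi$ with
$$\big\|\,\|\phi-P_{\pi T}*(\zeta D_0)\|_{C^2(I_1)}\big\|_{L^q}\le C_q\Lambda T \tag{3}$$
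such that, for $K\ge K_0(T)$, with probability at least $1-K^{-1/20}$,
$$\max_{i/K\in I}|x_i(T)-y_i(T)-\phi(i/K)|\le K^{-1/20}. \tag{4}$$

*Proof.* The constant in (3) will not depend on $T$. Other constants may.

**Step 1: local averages.** Let $g$ be smooth and supported in $\operatorname{supp}\zeta$. Up to a constant, $\langle g,h\rangle=\sum_{i\in W}f(s_i)$, where $f'=g$. Put
$$Q(s,s')=\chi(s)\chi(s')\frac{g(s)-g(s')}{s-s'} .$$
Symmetrization gives
$$\sum_ig(s_i)(b_i-r(s_i))=-K\int\chi\,\mathcal Cg\,d\mu+\frac12\iint Q\,d\mu\,d\mu-\frac12\int g'\,d\mu .$$
Integrating by parts and using (G1), the last two terms are $O_\prec(\|g\|_{C^3})$. Itô's formula therefore yields
$$d\langle g,h\rangle=\sqrt{\tfrac2{\beta K}}\sum_ig(s_i)\,dB_i+\Big[-\langle(\chi\mathcal Cg)',h\rangle+\langle g,r\rangle+O_\prec\big(\|g\|_{C^3}/K\big)\Big]dt. \tag{5}$$
By (G1) and Burkholder's inequality, the martingale parts for $x$ and $y$ differ by $O_\prec(\|g\|_{C^1}/K)$.

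Let $\eta=K^{-1/5}$, $s\in I_1$ and $t\in[T/2,T]$. Write $P_{a,s}=P_a(\cdot-s)$. At time $\tau\le t$, apply (5) with
$$g_\tau=\zeta P_{\eta+\pi(t-\tau),s}.$$
The error is $O_\prec(\eta^{-4}/K)=O_\prec(\eta)$. Since $-\pi\partial_aP_a=(\mathcal CP_a)'$, we have $\partial_\tau g_\tau-(\chi\mathcal Cg_\tau)'=e_{\eta+\pi(t-\tau),s}$, where
$$e_{a,s}=\zeta(\mathcal CP_{a,s})'-(\chi\,\mathcal CP_{a,s})'+\big(\chi\,\mathcal C((1-\zeta)P_{a,s})\big)'.$$
The first two terms cancel near $s$, and the third involves $P_{a,s}$ only away from $s$. So $e_{a,s}\in C_c^\infty(J^*)$ is smooth in all its variables, uniformly down to $a=0$.

Define
$$\phi_t(s)=P_{\pi t}*(\zeta D_0)(s)+\int_0^t\Big[\langle e_{\pi(t-\tau),s},D_\tau\rangle+P_{\pi(t-\tau)}*\big(\zeta(r^x_\tau-r^y_\tau)\big)(s)\Big]d\tau .$$
By (G3) and stationarity, $\phi=\phi_T$ satisfies (3). Also $\|\phi_t\|_{C^2(I_1)}\prec1$ and $\|\partial_t\phi_t\|_\infty\prec1$. Dropping $\eta$ from the subscripts costs $O_\prec(\eta)$, so (5) gives
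$$P_\eta*(\zeta D_t)(s)=\phi_t(s)+O_\prec(\eta).$$

Let $W'$ be the set of labels within distance $A^2$ of $W$. For $i,j\in W'$, put
$$p_{ij}=K^{-1}P_\eta\big((i-j)/K\big)\,\mathbf 1_{|i-j|>A^2}.$$
Now expand $\langle g,D_t\rangle=\sum_j[f(x_j/K)-f(y_j/K)]$ to first order. For $i/K\in I_1$ we get $\sum_jp_{ij}=1+O(\eta)$ and
$$\sum_jp_{ij}\big(x_j(t)-y_j(t)\big)=\phi_t(i/K)+O_\prec(\eta). \tag{6}$$

**Step 2: a barrier.** Put $t_0=T-A\eta$ and $\theta=A^3\eta$. Restrict to the event $\|\phi_{t_0}\|_{C^2(I_1)}\le A$. It is determined at time $t_0$ and fails with probability $O(K^{-D})$.

Take a cutoff $\zeta_1\in C_c^\infty(I_1)$ equal to $1$ near $\bar I$. For $t\in[t_0,T]$, set
$$\Theta=\zeta_1\phi_{t_0}+3A(1-\zeta_1)+\theta,\qquad \tilde y_i=y_i+\Theta(y_i/K),\qquad z_i=x_i-\tilde y_i .$$
Then $\|\Theta\|_{C^2}\le CA$, and $\Theta\ge\phi_{t_0}+\theta$ on $I_1$. Every frozen label in $W'$ has $z_i<0$.

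Call time $t$ good if both of the following hold:

- $|x_i-i|$ and $|y_i-i|$ for $i\in KJ^*$, as well as $R^x_t$ and $R^y_t$, are at most $A$;
- the left side of (6) is within $A^2\eta$ of $\phi_{t_0}(i/K)$ whenever $i/K\in I_1$.

Each fixed time is good with probability $1-O(K^{-D})$. At a good time, $z_i>0$ forces $i/K\in I_1$. For such $i$ we have $\sum_jp_{ij}\Theta(y_j/K)=\Theta(i/K)+O(A\eta\log K)$, and hence
$$\sum_jp_{ij}z_j\le-\theta/2. \tag{7}$$

Write $X_{ij}=x_i-x_j$, $Y_{ij}=\tilde y_i-\tilde y_j$ and $\alpha_{ij}=Y_{ij}/(y_i-y_j)$. Then $|\alpha_{ij}-1|\le CA/K$, and
$$\frac{1+\Theta'(y_i/K)/K}{y_i-y_j}=\frac{\alpha_{ij}^2}{Y_{ij}}+O(A/K^2).$$
By Itô's formula, for $i\in W$,
$$dz_i=O(AK^{-1/2})\,dB_i+\Big[K\sum_{j\in W'\setminus\{i\}}\Big(\frac1{X_{ij}}-\frac{\alpha_{ij}^2}{Y_{ij}}\Big)+\varrho_i\Big]dt .$$
The remainder always satisfies $|\varrho_i|\le K^C(1+R_t^x+R_t^y)$. At a good time it satisfies $|\varrho_i|\le CA$ for $i/K\in I_1$. Indeed, the part of $b_i$ not coming from $W'$ is then $O(K)$, and it differs between the two systems by $O(A)$.

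Consider $\mathcal E=\frac12\sum_{i\in W}(z_i^+)^2$. Its Itô correction is at most $CA^2$. A pair $i>j$ in $W'$ contributes
$$K(z_i^+-z_j^+)\Big(\frac1{X_{ij}}-\frac{\alpha_{ij}^2}{Y_{ij}}\Big)$$
to its drift. Here $z_i^+-z_j^+$ equals $X_{ij}-Y_{ij}$ times a number in $[0,1]$. For all $X,Y>0$,
$$(X-Y)\Big(\frac1X-\frac{\alpha^2}Y\Big)=1+\alpha^2-\frac YX-\alpha^2\frac XY\le(1-\alpha)^2 .$$
So each pair contributes at most $CA^2/K$, however close its particles are. In particular, the drift is always at most $K^C(1+R_t^x+R_t^y)$, and bad times contribute negligibly to its expectation.

At a good time, the pairs with $|i-j|\le A^2$ contribute at most $CA^4$ in total. For the other pairs, $X_{ij}$ and $Y_{ij}$ are comparable to $i-j$. Replacing $\alpha_{ij}^2$ by $1$ in them costs at most $CA\log K\sum z_i^+$, and $K/(X_{ij}Y_{ij})\ge c\,p_{ij}/\eta$. By (7), what remains is at most
$$-\frac c\eta\sum_{i>j}p_{ij}(z_i^+-z_j^+)(z_i-z_j)=-\frac c\eta\sum_iz_i^+\sum_jp_{ij}(z_i-z_j)\le-\frac c{2\eta}\sum_iz_i^+(z_i^++\theta).$$
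Since $\theta/\eta=A^3$, this absorbs all the errors that are linear in $z^+$. Thus
$$\frac d{dt}\mathbb E\mathcal E\le-\frac c\eta\,\mathbb E\mathcal E+CA^4 .$$
As $\mathcal E(t_0)\le CK^3$, we obtain $\mathbb E\mathcal E(T)\le CA^4\eta$. Markov's inequality gives $\max_iz_i(T)\le\frac12K^{-1/20}$ outside probability $O(K^{-0.09})$. This is the upper bound in (4). Exchanging $x$ and $y$ gives the lower bound. ∎

## 5. Transferring extremes

In this section $K=N$. Take $I_0\Subset I$ and a cutoff $\zeta_0\in C_c^\infty(I)$ equal to $1$ near $\bar I_0$. Define
$$\mathcal Tf(s)=\mathrm{p.v.}\int f(s')\,\partial_{s'}\big[\zeta_0(s')\log|s-s'|\big]ds',$$
so that $\mathcal Th(s)=\int\zeta_0(s')\log|s-s'|\,\mu(ds')$. Near $\bar I_0$,
$$\operatorname{Re}\mathcal L_N=\mathcal Th+\varsigma_N, \tag{8}$$
where $\varsigma_N(s)$ is a centred linear statistic of a test function that is smooth in both variables. In model (B) and in the circular model, $\varsigma_N$ is therefore tight in $C^1$.

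**Lemma 6.** Let $\delta=N^{-1/40}$ and $\|\phi\|_{C^2(I)}\le A$. Suppose that for $i/N\in I$,
$$|x_i-i|\le A,\qquad|y_i-i|\le A,\qquad|x_i-y_i-\phi(i/N)|\le\delta^2 .$$
Then $\pm h^x\simeq\pm(h^y+\phi)$ and $\mathcal Th^x\simeq\mathcal Th^y+\mathcal T\phi$ on $I_0$.

*Proof.* The local suprema of $\pm h$ occur at the particles and equal $\frac12\pm u_i$. This proves the first claim.

Let $U=\mathcal Th$. Its regularization $U_\delta=P_{\delta/N}*U$ is obtained by replacing $\log|v|$ with $l(v)=\log|v+i\delta/N|$. Since $l\ge\log|\cdot|$ and $\int(l-\log|\cdot|)=\pi\delta/N$, we have $U\le U_\delta+\pi\delta$.

Integration by parts gives $|U_\delta(s)|\le CA\log(N+|s|)$. The Poisson kernel has mass $O(\delta)$ outside $[-1/N,1/N]$. Hence
$$U_\delta(s)\le\sup_{|s'-s|\le1/N}U(s')+CA\delta\log N,$$
and so $U\simeq U_\delta$.

Now compare $U^x_\delta(s+\phi(s)/N)$ with $U^y_\delta(s)$, writing $s_j=y_j/N$. The argument $s-s_j$ of $l$ changes by $(\phi(s)-\phi(s_j)+O(\delta^2))/N$. This is $O(\delta)$ times $|s-s_j+i\delta/N|$, so we may expand to first order. The errors are negligible because
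$$\sum_j\frac{\delta^2}{N|s-s_j|+\delta}\le C(A\delta+\delta^2\log N).$$
Up to $o(1)$, the particle sum thus changes by a Riemann sum for
$$\int\Big[\zeta_0(s')\frac{\phi(s)-\phi(s')}{s-s'}+\zeta_0'(s')\phi(s')\log|s-s'|\Big]ds' .$$
The background integral changes by $-\phi(s)\,\mathcal C\zeta_0(s)+o(1)$. The total is $\mathcal T\phi(s)+o(1)$. ∎

Consider model (B) or the circular model. Pass to a subsequence along which $(\mathcal L_N,\Xi_N)$ converges in law, both for that model and for the circular model. Let $\mathcal K(\mathcal L)$ be the conditional law of the limit $\Xi$ given $\mathcal L$. Let $\mathcal K_\circ$ be the corresponding kernel for the circular model.

**Proposition 7.** Let $J^*_1,\dots,J^*_p\Subset(0,1)$ be intervals with disjoint closures. Couple $\mathcal L$ with independent copies $\mathcal L^{(1)},\dots,\mathcal L^{(p)}$ of the circular field so that $\psi_k=\mathcal L-\mathcal L^{(k)}$ has smooth imaginary part on $J_k^*$. Then $\psi_k$ is continuous there. Almost surely, under $\mathcal K(\mathcal L)$, the restrictions of $\Xi$ to the $J^*_k$ are independent, and the $k$-th has law $\mathcal K_\circ(\mathcal L^{(k)})$ translated by $\psi_k$.

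Such couplings exist by Lemma 3.

*Proof.* Choose the nested intervals above inside each $J_k^*$. It suffices to work on the intervals $I_0$, which can be taken to exhaust $J_k^*$. Continuity of $\psi_k$ follows from the limit of (8).

By Skorokhod's theorem, we can sample $x(0)$ from $\mathcal L$ and independent randomness so that its field tends to $\mathcal L$ in probability. Sample circular configurations $y^k(0)$ from $\mathcal L^{(k)}$ in the same way. Evolve $x$ in all $p$ windows. Evolve $y^k$ in the $k$-th window, with the same Brownian motions there.

Let $T=T_N\to0$ sufficiently slowly. By (3), the function $\phi$ in window $k$ tends to $\pi^{-1}\operatorname{Im}\psi_k$ in $C^2(I)$. Together with (4), the case $p=1$ proves **Theorem 2**.

For a smooth linear statistic $S=\sum f(s_i)$, reversibility gives
$$\mathbb E|S(T)-S(0)|^2\le2T\,(N/\beta)\,\mathbb E|\nabla S|^2\le C_fT .$$
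So the fields at time $T_N$ still tend to $\mathcal L$ and $\mathcal L^{(k)}$. The terms $\varsigma_N$ in (8) converge as distributions and are tight in $C^1$, so they converge uniformly. Lemma 6 now shows that every joint limit of the extremal processes at time $T_N$ satisfies
$$\Xi^x=\Xi^{y^k}+\psi_k\quad\text{on the $k$-th interval }I_0. \tag{9}$$

Let $\mathcal G=\sigma(\mathcal L,\mathcal L^{(1)},\dots,\mathcal L^{(p)})$. The configuration $x(T_N)$ has the stationary law and is conditionally independent of $\mathcal G$ given $\mathcal L$. Thus, for bounded $\mathcal G$-measurable $f$ and continuous $\Phi$,
$$\mathbb E[f\,\Phi(\Xi_N^x)]=\mathbb E\big[\mathbb E[f|\mathcal L]\,\Phi(\Xi^x_N)\big]\to\mathbb E[f\,\mathcal K(\mathcal L)\Phi].$$
To justify the limit, approximate $\mathbb E[f|\mathcal L]$ in $L^1$ by continuous functions of $\mathcal L$.

Hence $\Xi^x$ has conditional law $\mathcal K(\mathcal L)$ given $\mathcal G$. The pairs $(\mathcal L^{(k)},y^k(T_N))$ are independent, so the same argument gives conditional law $\bigotimes_k\mathcal K_\circ(\mathcal L^{(k)})$ for $(\Xi^{y^k})_k$. Now use (9). ∎

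## 6. The conditional law on the circle

### Input from the circular ensemble

Let $\Phi_n^*$ be the Szegő polynomial of the CβE, as in [PZ]. The process $\log\Phi_n^*(e^{i\theta})$ is stationary in $\theta$. The characteristic polynomial of size $n+1$ is
$$X=\Phi_n^*\,\big(1-e^{i(\gamma+\Psi_n)}\big),\qquad\Psi_n=(n+1)\theta-2\operatorname{Im}\log\Phi_n^*,$$
where $\gamma$ is an independent uniform angle.

For $\sigma\in\{1,i\}$, put $\varphi_n=2\operatorname{Re}(\sigma\log\Phi_n^*)$ and $\hat m_n=\sqrt{8/\beta}\,m_n$. Fix an integer $k$ and let $\theta_j=2\pi jk/n$. For $t\in[-2\pi k,0]$, define
$$D_j(t)=\begin{cases}\Phi_n^*(e^{i(\theta_j+t/n)})^2\,e^{-i(n+1)\theta_j-\hat m_n},&\sigma=1,\\ \exp(\varphi_n(\theta_j+t/n)-\hat m_n),&\sigma=i.\end{cases}$$
We use three results.

- **[PZ, Theorem 1.11].** There are deterministic measures $\mathfrak p_k$ and a random measure $\mathscr D$ with the following property. For each $w$, the points $(\theta_j,D_j)$ with $|\log\|D_j\|_\infty|\le w$ can be coupled with the corresponding points of a Cox process directed by $\mathscr D\otimes\mathfrak p_k$. With probability $1-o(1)$, the two sets are matched within $o(1)$ in uniform distance. Here $n\to\infty$ and then $k\to\infty$.
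- **[PZ, Theorems 1.1 and 1.4].** Both $\max2\log|X|-\hat m_n$ and $\max\varphi_n-\hat m_n$ have limiting distribution functions of the form $\mathbb E\exp(-c|\mathscr D|e^{-y\sqrt{\beta/2}})$, where $|\mathscr D|$ is the total mass.
- **[LNPZ, Theorems 1.2 and 1.9].** For both values of $\sigma$, $\mathscr D$ is a constant multiple of the critical chaos of the mean-zero Gaussian field on the circle, and $1/|\mathscr D|$ is exponentially distributed.

**Lemma 8.** For the CβE, each $\Xi_N^\#$ converges to a Cox process directed by $\mathscr D\otimes\nu^\#$, with $\nu^\#$ deterministic. Moreover $\nu^0(y,\infty)=ce^{-2y}$, $\nu^+=\nu^-$, and $\nu^\pm(y,\infty)\asymp e^{-2y}$ on $\mathbb R$.

*Proof.* By reflection it suffices to treat $2\operatorname{Re}(\sigma\log X)$ for $\sigma\in\{1,i\}$. Put $d=\log|D|$, and let $\{\cdot\}\in[0,2\pi)$ denote the residue modulo $2\pi$. Define
$$\mathcal M_\gamma(D)=\begin{cases}\sup_t\log\big(2|D(t)|-2\operatorname{Re}(e^{-i(\gamma+t)}D(t))\big),&\sigma=1,\\ \sup_t\big(d(t)+\pi-\{\gamma+t+d(t)\}\big),&\sigma=i.\end{cases}$$
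Up to a perturbation $t/n$ of the phase, the supremum of $2\operatorname{Re}(\sigma\log X)-\hat m_n$ over arc $j$ is $\mathcal M_\gamma(D_j)$ if $\sigma=1$, and $\mathcal M_{\gamma+\hat m_n+\theta_j}(D_j)$ if $\sigma=i$. In both cases $\mathcal M_\gamma\le\max d+\pi$. For $\sigma=i$, also $\mathcal M_\gamma\ge\max d-\pi$.

These functionals are stable under the coupling of [PZ]. For $\sigma=1$, $\mathcal M_\gamma$ is Lipschitz once it is truncated from below.

For $\sigma=i$, only the values of $d$ within $2\pi$ of its maximum matter, so we may assume that the logarithms are uniformly close. The functional is nondecreasing in $d$, and $\mathcal M_\gamma(e^\varepsilon D)=\mathcal M_{\gamma+\varepsilon}(D)+\varepsilon$. Hence an $\varepsilon$-perturbation of $d$ or of the phase changes it by $O(\varepsilon)$ in mean over $\gamma$.

Let $w_k\to\infty$ slowly, and put
$$a_k(\gamma,y)=\mathfrak p_k(|\max d|\le w_k,\ \mathcal M_\gamma>y).$$
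By stationarity, the law of $\max_j\mathcal M_\gamma(D_j)$ does not depend on $\gamma$. (For $\sigma=1$, keep the phase $t/n$ here.) This law is approximated, in Lévy distance and in mean over $\gamma$, by the law with distribution function $\mathbb Ee^{-|\mathscr D|a_k(\gamma,y)}$. So it forms a Cauchy sequence in $n$.

Inverting the Laplace transform of $|\mathscr D|$, we find that $a_k(\cdot,y)$ converges in measure to a constant $a(y)$, for all but countably many $y$. The same argument applied to $\max\varphi_n$ gives
$$\mathfrak p_k(y<\max d\le w_k)\to ce^{-y\sqrt{\beta/2}}.$$
Thus $a_k(\cdot,y)$ is bounded, and $a(y)\asymp e^{-y\sqrt{\beta/2}}$ for $\sigma=i$. For $\sigma=1$, the limit law of $\max\log|X|$ gives $a(y)=c'e^{-y\sqrt{\beta/2}}$.

For each arc $I$, bounded convergence gives $\int_Ia_k(\gamma+\theta,y)\,\mathscr D(d\theta)\to a(y)\mathscr D(I)$ in mean over $\gamma$. So the suprema over disjoint arcs $I_l$ have limiting joint distribution function $\mathbb E\exp(-\sum_la(y_l)\mathscr D(I_l))$. Rescale the heights by $\sqrt{\beta/8}$. ∎

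**Proposition 9.** There are constants $c_\beta,c'_\beta$ such that almost surely, under $\mathcal K_\circ(\mathcal L)$,
$$\Xi^0\sim\mathrm{Poi}(c'_\beta Z[\mathcal L^0]),\qquad(\Xi^+,\Xi^-)\sim\mathrm{Poi}(c_\beta Z[\mathcal L^+])\otimes\mathrm{Poi}(c_\beta Z[\mathcal L^-]). \tag{10}$$

*Proof.* **Shifts.** Let $\psi$ be a smooth element of the Cameron–Martin space of $\mathcal L$. Let $e_\psi(\mathcal L)$ be the density of the law of $\mathcal L+\psi$.

One Metropolis step with proposal $\mathcal L\pm\psi$ couples $\mathcal L$ with a copy of itself. The difference is smooth, and the copy equals $\mathcal L+\psi$ with positive conditional probability. By Proposition 7, $\mathcal K_\circ(\mathcal L+\psi)$ is almost surely $\mathcal K_\circ(\mathcal L)$ translated by $\psi$. Consequently, for bounded measurable $\Phi$,
$$\mathbb E[e_\psi(\mathcal L)\,\Phi(\mathcal L,\Xi)]=\mathbb E\,\Phi(\mathcal L+\psi,\Xi+\psi). \tag{11}$$

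**The measure $\nu^-$ is exponential.** The process $\Xi'=\Xi^-+\pi\sqrt{\beta/2}\,\bar u$ is the limit in Lemma 8. Choose $\psi$ of mean zero with $\psi^-$ equal to a constant $v$ on an arc $I$. By (11) and Cauchy–Schwarz, for every measurable set $\mathcal A$,
$$\mathbb P(\Xi'+\psi^-\in\mathcal A)^2\le C\,\mathbb P(\Xi'\in\mathcal A). \tag{12}$$

Put $a(y)=\nu^-(y,\infty)$ and fix $y<y'$. Given the number of points in $I\times(y,\infty)$, the number above $y'$ is binomial. Its parameter is $p=a(y')/a(y)$ for $\Xi'$, and $p'=a(y'-v)/a(y-v)$ for $\Xi'+\psi^-$.

Suppose $p\ne p'$. Let $\mathcal A_n$ be the event that there are at least $n$ such points and that the observed proportion is closer to $p'$ than to $p$. Then $\mathbb P(\Xi'\in\mathcal A_n)\le e^{-cn}$. But $\sum_n\mathbb P(\Xi'+\psi^-\in\mathcal A_n)=\infty$, because $\mathbb E\mathscr D(I)=\infty$. This contradicts (12).

So $a(y-v)/a(y)$ does not depend on $y$. Since $a\asymp e^{-2y}$, it follows that $a(y)=ce^{-2y}$.

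**Conditional marginals.** Let $\tilde\Xi^\#$ have the conditional law claimed in (10). By Lemma 8, [LNPZ] and the independence of $\bar u$ from the CβE, we can choose the constants so that $\Xi^\#$ and $\tilde\Xi^\#$ have the same unconditional law. Both satisfy (11). Therefore
$$\mathbb E[e_\psi\Phi(\Xi^\#)]=\mathbb E[e_\psi\Phi(\tilde\Xi^\#)].$$
The $e_\psi$ span a dense subspace of $L^2(\sigma(\mathcal L))$, so the conditional laws agree.

**Independence.** Condition on $\mathcal L$. By Proposition 7, the restrictions of $\Xi$ to separated intervals are independent. The same holds for adjacent intervals, since endpoints carry no mass.

Partition a compact interval into small intervals $I_l$. Let $p_l^\pm$ be the probability that $\Xi^\pm$ exceeds a given level on $I_l$. Since $Z[\mathcal L^+]$ and $Z[\mathcal L^-]$ are mutually singular, $\sum_l\min(p_l^+,p_l^-)\to0$ as the partition is refined.

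The probability of no exceedance on $I_l$ differs from $(1-p_l^+)(1-p_l^-)$ by at most $\min(p_l^+,p_l^-)$. So the joint distribution functions factorize. ∎

## 7. Proof of Theorem 1 for β-ensembles

Combine Lemma 3, Propositions 7 and 9, and the identity $Z[Y+\psi]=e^{2\psi}Z[Y]$. They show that every subsequential limit in model (B) satisfies (10) on $(0,1)$. This proves (b). For (a), it remains to control the edges.

Let $I=(\frac14,\frac34)$. For any configuration, put
$$U_K=\pi\sqrt{\beta/2}\,\max_{i/K\in I}|u_i|-m_K .$$

**Lemma 10.** In the circular model of size $K$, $\mathbb P(U_K>y)\le Cy^{-3/2}$ for $1\le y\le\log K$.

*Proof.* Let $K$ be large and $M\le\log^2K$. Couple the circular model of size $MK$ with $M$ independent circular models of size $K$, one for each block of $K$ labels. Use Proposition 5 with $T=1$. The small models remain independent, because they use disjoint sets of Brownian motions.

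Each function $\phi$ has supremum norm $O(\sqrt M)$ in $L^6$. So all $M$ of them are at most $CM^{2/3}$, with probability at least $0.9$. By tightness [CMN], the large model satisfies $\pi\sqrt{\beta/2}\max|u_i|\le m_K+\log M+C$ with probability at least $0.9$. Hence
$$\mathbb P(U_K\le C'M^{2/3})^M\ge\tfrac12 .$$
Take $M=\lfloor(y/C')^{3/2}\rfloor$. Bounded values of $y$ or $K$ are covered by enlarging $C$. ∎

Now couple model (B), at scale $K\le N$, with the circular model of size $K$. Lemma 4, Proposition 5 and Lemma 10 give, in model (B),
$$\mathbb P(U_K>2y+C)\le C(y^{-3/2}+K^{-1/20}),\qquad1\le y\le\log K .$$
Choose $y=\min(\log K,\frac18\log(N/K))$. For large $K$ we have $m_N-m_K\ge\frac12\log(N/K)$.

Sum over dyadic $K\in[K_0,\varepsilon N]$. Outside probability $C(\log K_0)^{-1/2}+C(\log\frac1\varepsilon)^{-1/2}$, all the labels covered satisfy
$$\pi\sqrt{\beta/2}\,|u_i|\le m_N-\tfrac14\log\tfrac1\varepsilon+C .$$
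On the same event the labels $i\le K_0/2$ have $|u_i|\le CK_0$, because $0\le x_i\le x_{K_0/2}$. The right edge is treated by reflection.

Thus the supremum of $\Xi_N^\pm$ near $0$ and $1$ tends to $-\infty$ in probability, as $N\to\infty$ and then the neighbourhood shrinks. By (10), this forces $Z^\pm<\infty$. It also extends the convergence to $[0,1]$, which proves (a). ∎

## 8. Proof of Theorem 1 for Wigner matrices

Here the components $\pm$ live on $[0,1]$, and the component $0$ lives on $(0,1)$. We write $\approx$ for "has the same subsequential limit laws". Let $t=N^{-\varepsilon_0}$, with $\varepsilon_0$ a small absolute constant. Put $\gamma_k=G^{-1}((k-\frac12)/N)$ and $\rho_k=\rho(\gamma_k)$.

We use rigidity and the local law [EYY1]. With $\mathsf G=(z-H)^{-1}$ and $\eta=\operatorname{Im}z\ge N^{-1+\varepsilon}$, they state
$$\lambda_k-\gamma_k\prec\frac1{N\rho_k},\qquad\mathsf G_{jk}-\omega\delta_{jk}\prec\sqrt{\frac{|\operatorname{Im}\omega|}{N\eta}}+\frac1{N\eta}.$$
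They imply $\mathsf G_{jk}\prec1+(N\eta)^{-1}$ for smaller $\eta$. By the resolvent expansion, the bounds used below persist when one entry changes by $N^{-1/2+\varepsilon}$. Exceptional events are negligible, because all the quantities we differentiate have deterministic polynomial bounds.

Let $\partial$ be the derivative in one real coordinate of $H$, with direction matrix $\mathsf E$. Then
$$\partial^pL_N(z)=-(p-1)!\operatorname{tr}(\mathsf G\mathsf E)^p. \tag{13}$$
We replace maxima of polynomially many numbers $a_j$ by the soft maximum $(\log N)^{-2}\log\sum_je^{a_j\log^2N}$. The error is $O(1/\log N)$, and its derivatives have polylogarithmic $\ell^1$ norms.

**Step 1: adding a Gaussian component.** We follow the four-moment method [TV, LLM]. Let $H^{\mathrm G}$ be an independent GOE or GUE matrix.

By [EYY2, Lemma 3.4], there is a Wigner matrix $\tilde H$, with uniform tail bounds and the same diagonal law as $H$, with the following property. The off-diagonal entries of
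$$\tilde H_t=e^{-t/2}\tilde H+(1-e^{-t})^{1/2}H^{\mathrm G}$$
match the first three moments of those of $H$, and match the fourth up to $O(t/N^2)$. The diagonal variances differ by $O(t/N)$.

Let $\delta=t^{1/100}$. Each component of $L_N(E+i0)$ is $\simeq$ the same component of its Poisson integral $L_N(E+i\delta/N)$. For the real part, this is the argument of Lemma 6, with $A$ replaced by an arbitrarily small power of $N$.

For the imaginary part, that argument bounds the Poisson integral from above. Conversely, $\operatorname{Im}L_N$ jumps only downwards and has slope $O(N)$. So $\pm\operatorname{Im}L_N(E)$ is at most its regularized value at $E\mp\sqrt\delta/N$, plus $o(1)$. If that point lies outside $[-2,2]$, then $\pm\operatorname{Im}L_N(E)\le1$, and $E$ does not affect the limit.

Now take soft maxima on a grid of $N^3$ energies. By (13), a smooth bounded function of finitely many of them has derivatives $O_\prec(\delta^{-5})$ up to order five. Exchanging the entries one at a time changes its expectation by $O_\prec(\delta^{-5}(t+N^{-1/2}))=o(1)$. Hence $\Xi_N^H\approx\Xi_N^{\tilde H_t}$.

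**Step 2: homogenization.** Let $H^{(1)}=\tilde H$, and let $H^{(0)}$ and $H'$ be independent Gaussian matrices. For $v\in\{0,1\}$, run Dyson Brownian motions $\lambda(t)$ from $H^{(v)}$ and $\lambda'(t)$ from $H'$, with the same noise. Then $\lambda(t)$ has the eigenvalue law of $\tilde H_t$ if $v=1$, and of $H^{\mathrm G}$ if $v=0$.

Define $z_t$ by $\omega(z_t)=e^{-t/2}\omega(z)$. It lies at distance at least $ct^2$ from $[-2,2]$. Landon and Xian [LX, Theorem 1.2] prove an estimate that gives, for all $k$,
$$N\rho_k\big(\lambda_k(t)-\lambda_k'(t)\big)=\frac1\pi\operatorname{Im}\sum_j\frac{\lambda_j(0)-\lambda'_j(0)}{\gamma_j-(\gamma_k+i0)_t}+O_\prec\Big(\frac1{Nt^3}\Big).$$
Put $\Delta(z)=(L_N^{H^{(v)}}-L_N^{H'})(z_t)$. By Taylor expansion and rigidity,
$$N\rho_k\big(\lambda_k(t)-\lambda_k'(t)\big)=\pi^{-1}\operatorname{Im}\Delta(\gamma_k)+O_\prec(t^{-4}/N). \tag{14}$$

As a function of $\omega$, $\Delta$ has derivatives $O_\prec(t^{-C})$ and is real on the real axis. Hence $\operatorname{Im}\Delta(\gamma_k)\prec t^{-C}\rho_k$. Let $\phi=\pi^{-1}\operatorname{Im}\Delta\circ G^{-1}$. Then (14) and rigidity give, for all $k$,
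$$NG(\lambda_k(t))-NG(\lambda_k'(t))=\phi(k/N)+O_\prec(t^{-C}N^{-1/3}).$$
This compares the imaginary parts on all of $[0,1]$.

For the real part, apply Lemma 6 and (8). By (14), a smooth linear statistic with test function $f$ differs between the two systems by $\pi^{-1}\int f'\operatorname{Im}\Delta+o(1)$. Adding $\mathcal T\phi$ to the difference of the terms $\varsigma_N$ therefore gives
$$\frac1\pi\,\mathrm{p.v.}\int_{-2}^2\frac{\operatorname{Im}\Delta(x)}{x-E}\,dx=\operatorname{Re}\Delta(E).$$
The equality holds because $\Delta$ is analytic off $[-2,2]$, real on the rest of the real axis, and zero at infinity.

We have shown that, componentwise,
$$\mathcal L_N^{\lambda(t)}\simeq\mathcal B+L_N^{H^{(v)}}(z_t),\qquad\mathcal B=\mathcal L_N^{\lambda'(t)}-L_N^{H'}(z_t), \tag{15}$$
where $z=G^{-1}(s)+i0$. The field $\mathcal B$ is independent of $H^{(v)}$.

**Step 3: comparing the coarse fields.** Condition on $\mathcal B$. On each cell $[\frac{k-1}N,\frac kN]$, the second term of (15) is within $o(1)$ of its value at $z_k=(\gamma_k+i0)_t$. After taking soft maxima, it suffices to compare $\mathbb E\Phi((L_N(z_k))_k)$ for functions $\Phi$ whose first five derivatives have polylogarithmic $\ell^1$ norms.

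Interpolate by $H^{(v)}=\sqrt v\,H^{(1)}+\sqrt{1-v}\,H^{(0)}$. Let $k_p(v)$ be the $p$-th cumulant of a real coordinate of $H^{(v)}$. The cumulant expansion gives
$$\frac d{dv}\mathbb E\Phi=\sum_{\text{coordinates}}\ \sum_{p=2}^4\frac{k_p'(v)}{p!}\,\mathbb E\,\partial^p\Phi+O_\prec(N^{-1/2}).$$
At the points $z_k$ we have $\|\mathsf G\|\prec t^{-2}$ and $\mathsf G_{ij}-\omega\delta_{ij}\prec\epsilon$, where $\epsilon=N^{-1/2}/t$. We evaluate the terms using (13).

- **Diagonal coordinates.** Only $p=2$ survives the summation. Here $\partial L_N=-\omega+O_\prec(\epsilon)$ and $\partial^2L_N=-\omega^2+O_\prec(\epsilon)$.
- **Off-diagonal coordinates, $p=2$.** The variance is constant in $v$, so there is no contribution.
- **Off-diagonal coordinates, $p=3$.** We have $\operatorname{tr}\mathsf G\mathsf E\prec\epsilon$, $\partial^2L_N=-2\omega^2+O_\prec(\epsilon)$ and $\operatorname{tr}(\mathsf G\mathsf E)^3=3\omega^2\operatorname{tr}\mathsf G\mathsf E+O_\prec(\epsilon^2)$. Up to $O_\prec(\epsilon^2)$, $\partial^3\Phi$ is therefore real-linear in the traces $\operatorname{tr}\mathsf G\mathsf E$, with coefficients independent of the coordinate. The sum of the matrices $\mathsf E$ over real parts has trace norm $O(N)$. Over imaginary parts it is $(i\operatorname{sgn}(j-j'))$ up to sign, which has trace norm $O(N\log N)$. The total contribution is $O_\prec(N^{-1/2}t^{-2})$.
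- **Off-diagonal coordinates, $p=4$.** Since $\partial^4L_N=-12\omega^4+O_\prec(\epsilon)$, we get $\partial^4\Phi=12\Phi''[\omega^2,\omega^2]-12\Phi'[\omega^4]+O_\prec(\epsilon)$.

The fourth cumulant of $\tilde H$ is $\kappa_4+O(t)$. Altogether,
$$\frac d{dv}\mathbb E\Phi=\frac{\kappa_2}2\mathbb E\big(\Phi''[\omega,\omega]-\Phi'[\omega^2]\big)+\frac{v\kappa_4}2\mathbb E\big(\Phi''[\omega^2,\omega^2]-\Phi'[\omega^4]\big)+o(1).$$
By Gaussian integration by parts, the main terms cancel if we add to $L_N$ the independent field
$$g_v=\sqrt{C_0-v\kappa_2}\;\mathcal N\omega+\sqrt{C_0-v^2\kappa_4/2}\;\mathcal N'\omega^2+\tfrac12v\kappa_2\omega^2+\tfrac14v^2\kappa_4\omega^4 .$$
Here $\mathcal N,\mathcal N'$ are independent standard normals and $C_0$ is a large constant. Since $g_v(z_t)-g_v(z)\to0$ uniformly, Steps 1–3 give
$$\Xi_N^H+g_1\approx\Xi_N^{H^{\mathrm G}}+g_0. \tag{16}$$

**Step 4: removing the added field.** By the definition of the limiting fields, $\mathcal L^H+g_1$ and $\mathcal L^{H^{\mathrm G}}+g_0$ have the same law.

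Consider either the pair of components $\pm$ or the component $0$. Let $\tilde\Xi$ have the law (10) built from $\mathcal L^H$, and let $\Xi$ be a subsequential limit of $\Xi_N^H$. By (16) and Section 7, $\Xi+g_1$ and $\tilde\Xi+g_1$ have the same law. This remains true after any deterministic translation.

Consequently, for continuous $\Phi$, the bounded continuous function
$$(a_1,a_2)\mapsto\mathbb E\Phi(\Xi+a_1\omega+a_2\omega^2)-\mathbb E\Phi(\tilde\Xi+a_1\omega+a_2\omega^2)$$
has zero convolution with a nondegenerate Gaussian density. It must therefore vanish. Hence $\Xi$ and $\tilde\Xi$ have the same law, and Theorem 1 follows. ∎
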